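\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\s}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Def}{Def}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{On stable currents in quarter-pinched spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Real analytic metrics on $\s^{15}$ with sectional curvature $0.254<K<1$ are constructed which carry a nonzero stable rectifiable $8$-cycle with real multiplicities. Hence the Lawson--Simons conjecture is false for varifolds and for real rectifiable currents, even under global pinching. The metrics carrying stable varifolds include a $C^2$-open set of strictly $1/4$-pinched metrics.
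\end{abstract}

\maketitle

\section{Introduction}

Simons \cite{Si} proved that a round sphere contains no stable compact minimal submanifold, and Lawson and Simons \cite{LS} extended this to currents and to varifolds. Their proof adds up the second variations along a suitable family of ambient vector fields. The same method lies behind many later classifications of stable submanifolds of high codimension, such as that of Torralbo and Urbano \cite{TU1} in the product of a sphere and an arbitrary manifold.

The central question of the subject is how much of this depends only on curvature. Lawson and Simons \cite[p.~438]{LS} conjectured that their nonexistence theorem remains true in every compact simply connected manifold with $1/4<K\le 1$. The complex projective space shows that the strict inequality is needed. Like the theorem, the conjecture has been studied for submanifolds, for currents and for varifolds; see \cite{H,HW}.

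It is known to hold for minimal two-spheres \cite{A,MM}, for metrics $C^2$-close to the round one \cite{HW}, under a stronger pinching which depends on the dimension \cite{H}, for Euclidean hypersurfaces \cite{SX}, and for submanifolds of dimension $2\le k\le n-4$ of conformal $n$-spheres \cite{FT}. (For the constant $0.77$ announced in \cite{SX}, see the discussion in \cite{FT}.) In the opposite direction, Berger spheres contain stable minimal submanifolds \cite{Z,TU2}, but the pinching in these examples does not exceed $1/5$.

In this paper we show that the conjecture fails for varifolds and for rectifiable cycles with real multiplicities. We call a stationary varifold \emph{coercive} if its second variation along a vector field $V$ is bounded below by a positive multiple of $\|V\|_{H^1}^2$. The terms \emph{continuous} and \emph{positive} are defined in Section 2.

\begin{theorem}\label{t1}
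There is a nonempty $C^2$-open set $\mathcal U$ of smooth Riemannian metrics on $\s^{15}$ such that every metric in $\mathcal U$ satisfies $0.254<K<1$ and carries a continuous, positive, stationary and coercive $8$-varifold.
\end{theorem}

These varifolds are diffuse. Our second result, valid in any closed analytic manifold, turns them into rectifiable cycles.

\begin{theorem}\label{t2}
Let $M^n$ be a closed real analytic Riemannian manifold carrying a continuous, positive, stationary and coercive $k$-varifold, $2\le k<n$. Then there are oriented embedded minimal $k$-disks $D_i$, any two meeting in a set of $k$-dimensional measure zero, and real numbers $\theta_i>0$, such that
\[
T=\sum_{i=1}^\infty\theta_i[D_i]
\]
has finite nonzero mass, $\partial T=0$, and, for some $c_0>0$,
\[
\frac{d}{dt}\Big|_{t=0}\mass(\phi_{t\#}T)=0,\qquad
\frac{d^2}{dt^2}\Big|_{t=0}\mass(\phi_{t\#}T)\ge c_0\int_M|V|^2
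\]
for the flow $\phi_t$ of every smooth vector field $V$.
\end{theorem}

Analytic metrics are $C^2$-dense, so the two theorems give the main conclusion of the paper.

\begin{corollary}
There is a real analytic metric on $\s^{15}$ with $0.254<K<1$ and a nonzero rectifiable $8$-cycle $T$, with real multiplicities and finite mass, with the following property. For the flow $\phi_t$ of any nonzero smooth vector field, $\mass(\phi_{t\#}T)>\mass(T)$ for all small $t\neq0$.
\end{corollary}

The construction gives no positive lower bound for the $\theta_i$. So we do not settle the conjecture for smooth submanifolds or for integer multiplicities. Theorem \ref{t1} does show that those cases cannot be obtained by the argument of \cite{LS}. For a metric in $\mathcal U$, no family of ambient vector fields has a summed second variation integrand which is negative on all $8$-planes, even after a first variation term is added.

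The example comes from the octonionic Hopf fibration with slightly lengthened fibres. Its horizontal distribution is not integrable, but it defines a stationary varifold. This varifold is unstable for two reasons. The first is that the mixed sectional curvatures are large. We concentrate the mass on thin tubes and lower these curvatures there, using the logarithmic cutoff of Gromov's local flexibility lemma (see \cite{BH}). The second is a term given by a Dirac operator on the fibres. As it is only of first order, it can be controlled by adding a small multiple of the preimages of the great circles of $\s^8$. In the proof of Theorem \ref{t2}, diffuse mass is repeatedly exchanged for small minimal disks, each held in place by a fan of minimal collars.

\section{Preliminaries}

Let $(M^n,g)$ be closed, let $2\le k<n$, and let $G\to M$ be the bundle of oriented $k$-planes. We write $R(x,y,z,w)=\la R(x,y)z,w\ra$, with the sign for which $R(x,y,y,x)$ gives the sectional curvature. The $L^2$ and $H^1$ norms on $M$ are denoted by $\|\cdot\|_0$ and $\|\cdot\|_1$.

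A \emph{varifold} is a finite nonnegative Borel measure $\mu$ on $G$, and its mass is $\mass(\mu)=\mu(G)$. Orientations are used only to associate to $\mu$ the current $\omega\mapsto\int\omega(P)\,d\mu$, whose boundary we denote by $\partial\mu$. The first variation is $\delta\mu(V)=\int\dv_PV\,d\mu$, and $\mu$ is \emph{stationary} if $\delta\mu=0$. For an orthonormal basis $\{e_i\}$ of $P$ put
\begin{align*}
N_P(V)&=(\dv_PV)^2-\sum_{i,j}\la\nabla_{e_i}V,e_j\ra\la\nabla_{e_j}V,e_i\ra,\\
\Theta_P(V)&=\sum_i|(\nabla_{e_i}V)^\perp|^2+N_P(V)-\sum_iR(V,e_i,e_i,V),
\end{align*}
and $Q_\mu(V)=\int\Theta_P(V)\,d\mu$. The second derivative of the mass along the flow of $V$ is $Q_\mu(V)+\delta\mu(\nabla_VV)$; see \cite{LS}. Thus a stationary $\mu$ is coercive when $Q_\mu\ge c\|\cdot\|_1^2$ for some $c>0$.

Let $\Sigma$ be a minimal submanifold with second fundamental form $\sigma$ and shape operators $A_\eta$. Write $V=V^\top+\eta$ with $\eta$ normal. The Gauss and Codazzi equations give
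\begin{equation}\label{jac}
\Theta_{T\Sigma}(V)=\mathcal J(\eta)+\dv_\Sigma Z,
\end{equation}
where
\begin{align*}
\mathcal J(\eta)&=|\nabla^\perp\eta|^2-|A_\eta|^2-\sum_iR(\eta,e_i,e_i,\eta),\\
Z&=(\dv_\Sigma V^\top)V^\top-\nabla^\Sigma_{V^\top}V^\top+2A_\eta V^\top .
\end{align*}

A varifold, or a signed measure on $G$, is \emph{continuous} if it has the form $\mu_x\,d\mathrm{vol}(x)$, where the measures $\mu_x$ on the fibres $G_x$ depend weakly continuously on $x$. In that case we put
\[
\|\mu\|=\sup\Big\{\int F\,d\mu_x\ :\ x\in M,\ \|F\|_{C^1(G_x)}\le1\Big\},
\]
so that $|Q_\mu(V)|\le C\|\mu\|\,\|V\|_1^2$. Let $\iota$ be the varifold for which $\iota_x$ is the invariant probability measure. We say that $\mu$ is \emph{positive} if $\mu\ge\tau\iota$ for some $\tau>0$.

A quadratic form on smooth vector fields will be called \emph{tame} if it is bounded below by a quadratic form which is sequentially weakly continuous on $H^1$. If $\mu$ is a continuous varifold, then $Q_\mu$ is tame. Indeed, $N_P$ is a combination of $2\times2$ minors of $\nabla V$, and integrals of such minors against continuous functions are weakly continuous.

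Let $\Pi_P=\sum e_i\otimes e_i$, and call $\Pi=\int\Pi_P\,d\mu_x$ the \emph{tensor} of a continuous $\mu$. If $g'$ is another metric, let $\Pi'$ be defined in the same way with $g'$-orthonormal bases, and let $\mathcal C=\nabla'-\nabla$. Integration by parts shows that $\mu$ is stationary for $g'$ if and only if, as distributions,
\begin{equation}\label{stat}
\dv\Pi'+\mathcal C(\Pi')=0 .
\end{equation}
Let $\Def$ be the symmetrized covariant derivative. The operator $\dv\Def$ is elliptic and self-adjoint, and its kernel consists of the Killing fields. Hence
\[
\mathcal K=\Def(\dv\Def)^{-1}
\]
is a right inverse of $\dv$ on the $L^{n+1}$ fields orthogonal to the Killing fields. It takes values in $W^{1,n+1}$, so it is compact as a map into $C^0$.

\begin{lemma}\label{l1}
\begin{enumerate}
\item $Q_\iota\ge c_1\|\cdot\|_1^2-c_2\|\cdot\|_0^2$ for some $c_1,c_2>0$.
\item Every continuous symmetric tensor $S$ is the tensor of $\rho\iota$ for a continuous function $\rho$ on $G$ with $|\rho|\le C|S|$. This remains true, with a uniform $C$, if tensors are computed in a metric $C^0$-close to $g$.
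\item Let $\nu$ be a signed measure on $G$. Suppose either that $\nu$ is continuous with $\|\nu\|\le\eps$, or that $\delta\nu$ and $\partial\nu$ are represented by continuous fields bounded by $\eps$. Then $\delta(\nu+\rho\iota)=0$ and $\partial(\nu+\rho\iota)=0$ for some continuous $\rho$ with $|\rho|\le C\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The average of $\sum|(\nabla_{e_i}V)^\perp|^2$ over $G_x$ is a positive multiple of $(n+1)|\nabla V|^2-\tr(\nabla V)^2-(\dv V)^2$. The average of $N_P$ is a multiple of $(\dv V)^2-\tr(\nabla V)^2$. The latter expression has integral $\int\mathrm{Ric}(V,V)$, and $\tr(\nabla V)^2\le|\nabla V|^2$.

(2) The $\Pi_P$ span the symmetric tensors, so $S'\mapsto\int\la S',\Pi_P\ra\Pi_P\,d\iota_x$ is invertible.

(3) In the same way, a function $\rho$ which is linear in the unit $k$-vector of $P$ produces any given continuous $k$-vector field as the current of $\rho\iota$. This $\rho$ is odd under change of orientation and the one in (2) is even. So the tensor and the current can be prescribed independently, which settles the first case. In the second case, $\delta\nu$ annihilates the Killing fields and $\partial\nu$ is a boundary. Thus $\mathcal K$ and the Green operator of the Hodge Laplacian give a continuous tensor and a continuous $k$-vector field, both of size $O(\eps)$, which cancel them.
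\end{proof}

We now describe the ambient space; see \cite[Chapter 9]{B} for Riemannian submersions. Let $\pi:\s^{15}=\Spin(9)/\Spin(7)\to\s^8$ be the Hopf fibration, with horizontal and vertical distributions $\cH$ and $\cV$ of ranks $8$ and $7$. If $g_0$ is the unit round metric, put
\[
g=q^{-1}g_0|_\cH+q^{-2}g_0|_\cV,\qquad q=0.87 .
\]
The base has curvature $4q$, and the fibres are totally geodesic with curvature $q^2$. Below, $X,Y$ are horizontal, $U,W$ are vertical, and $\{e_i\}$, $\{\xi_\alpha\}$ are orthonormal bases of $\cH$ and $\cV$. We decompose
\[
\nabla_XY=D_XY+A_XY,\qquad \nabla_XU=J_UX+D_XU,\qquad \nabla_UY=L_UY+J_UY .
\]
In the first two formulas the summands are the horizontal and the vertical parts. In the third, $L$ is the flat connection along the fibres for which basic fields are parallel. Then $\la A_XY,U\ra=-\la J_UX,Y\ra$, the map $J_U$ is skew, and $J_U^2=-|U|^2$ for every value of $q$.

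The central element of the isotropy group $\Spin(7)$ acts as $-1$ on $\cH$ and as $1$ on $\cV$. So invariant tensors with an odd number of horizontal arguments vanish. In particular $DJ=0$. Put
\[
B(U,W;X,Y)=\la J_UX,J_WY\ra-\la U,W\ra\la X,Y\ra .
\]
This tensor is skew in each pair, and $|B|\le|U\wedge W|\,|X\wedge Y|$.

For basic $X,Y$ we have $D_XU=[X,U]$, and therefore
\begin{equation}\label{comm}
D^2_{X,Y}U-D^2_{Y,X}U=2[A_XY,U].
\end{equation}
It follows that $R(X,Y,U,W)=2B(U,W;X,Y)-2\la\nabla_U(A_XY),W\ra$. This vanishes for the round metric. On fixed vector fields, the two terms scale as $q^{-3}$ and $q^{-2}$. Hence
\begin{equation}\label{dA}
\begin{aligned}
\la\nabla_U(A_XY),W\ra&=qB(U,W;X,Y),\\
R(X,Y,U,W)&=2(1-q)B(U,W;X,Y).
\end{aligned}
\end{equation}
By O'Neill's formulas, horizontal planes have curvature $4q-3=0.48$ and mixed planes have curvature $1$. The Bianchi identity then gives, for $x=X+U$ and $y=Y+W$,
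\begin{equation}\label{curv}
\begin{split}
R(x,y,y,x)={}&0.48\,|X\wedge Y|^2+v\,|U\wedge W|^2\\
&+m\,|X\otimes W-Y\otimes U|^2-0.78\,B(U,W;X,Y),
\end{split}
\end{equation}
where $0.78=6(1-q)$ and $(m,v)=(1,q^2)$. Let $\widetilde R$ be the algebraic curvature tensor defined by \eqref{curv} with $(m,v)=(0.26,1)$.

\begin{lemma}\label{l2}
Every convex combination of $R$ and $\widetilde R$ has sectional curvatures in $[0.26,1.02]$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis $x,y$ of the plane with $\la X,Y\ra=\la U,W\ra=0$. The three norms $a,b,c$ appearing in \eqref{curv} then satisfy $a^2+b^2+c^2=1$ and $c^2\ge2ab$. Also $|B|\le ab$. So it is enough that
\begin{align*}
\sqrt{0.22\,(v-0.26)}+(m-0.26)&\ge0.39,\\
\sqrt{0.54\,(1.02-v)}+(1.02-m)&\ge0.39 .
\end{align*}
Both inequalities hold for $(m,v)=(1,0.7569)$ and for $(m,v)=(0.26,1)$.
\end{proof}

Finally, we need the operators
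\[
\mathcal SU=\sum_iJ_{D_{e_i}U}\,e_i,\qquad \cD Y=\sum_\alpha J_{\xi_\alpha}L_{\xi_\alpha}Y .
\]

\begin{lemma}\label{l3}
\begin{enumerate}
\item $\|\mathcal SU\|_0^2=\|DU\|_0^2+48q\|U\|_0^2$.
\item $\cD$ is symmetric and $L^*L=\cD^2-6q\cD$.
\item For each $\Spin(9)$-isotypic component of the space of vector fields there is an integer $j\ge1$ such that, on this component, $\cD$ has no positive eigenvalue other than $q(j+6)$, and
\[
\|DU\|_0^2\ge8qj\|U\|_0^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $|\mathcal SU|^2=|DU|^2+\sum B(D_{e_i}U,D_{e_j}U;e_i,e_j)$. Take the $e_i$ basic and write $A_{ij}=A_{e_i}e_j$. Integrating by parts and using \eqref{comm}, the integral of the last sum becomes
\[
\int\sum_{i,j}B(U,\nabla_UA_{ij}-\nabla_{A_{ij}}U;e_i,e_j).
\]
By \eqref{dA}, the first term of the integrand is $q\sum_{\alpha,i,j}B(U,\xi_\alpha;e_i,e_j)^2=48q|U|^2$. The second is a combination of the traces $\tr(J_{\xi_\alpha}J_{\xi_\beta}J_{\xi_\gamma})$. These vanish, because each product anticommutes with $J_{\xi_\delta}$ for $\delta\notin\{\alpha,\beta,\gamma\}$.

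(2) Differentiate $J$ along a fibre, using $L$ on $\cH$. By \eqref{dA}, $(\nabla_UJ)_U=0$, and $(\nabla_UJ)_W=-qJ_UJ_W$ when $U\perp W$. The first identity gives the symmetry. Together they give $\cD^2=L^*L+6q\cD$.

(3) We use the standard branching rule and Casimir formula on spheres; see \cite{IT}. The stabilizer $\Spin(8)$ of a point of $\s^8$ acts on the tangent space $\R^8$ with highest weight $\epsilon=(1,0,0,0)$. It acts on the fibre $\s^7$ through the half-spin representation with highest weight $\omega=(\frac12,\frac12,\frac12,\frac12)$. Put $\omega'=(\frac12,\frac12,\frac12,-\frac12)$.

Horizontal fields along this fibre decompose into the spaces $E_j\otimes\R^8$, where $E_j$ is the space of spherical harmonics of degree $j$. On $E_j\otimes\R^8$ we have $L^*L=q^2j(j+6)$. So, by (2), the eigenvalues of $\cD$ there belong to $\{q(j+6),-qj\}$. If $j=0$, then $\cD=0$. If $j\ge1$, there are two irreducible summands, with highest weights $j\omega+\epsilon$ and $(j-1)\omega+\omega'$. The second is the smaller one, since triality carries it to $(j-1)\omega+\epsilon$. The trace of $\cD$ on $E_j\otimes\R^8$ is zero, because the $J_U$ are traceless. Hence the positive eigenvalue occurs exactly on the summand
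\begin{equation}\label{plus}
(j-1)\omega+\omega'=\big(\tfrac j2,\tfrac j2,\tfrac j2,\tfrac j2-1\big).
\end{equation}

Vector fields tangent to the fibre decompose into the representations with highest weights
\[
w=l\omega\qquad\text{and}\qquad w=(l-1)\omega+(1,1,0,0),\qquad l\ge1 .
\]
The representation of $\Spin(9)$ with highest weight $\Lambda$ contains the $\Spin(8)$-type $w$ if and only if
\[
\Lambda_1\ge w_1\ge\Lambda_2\ge w_2\ge\Lambda_3\ge w_3\ge\Lambda_4\ge|w_4| .
\]
Vertical fields of type $w$ are sections of a homogeneous bundle over $\s^8$, on which $D$ is the canonical connection. So, on the $\Lambda$-isotypic part, $D^*D$ is $4q$ times the difference of the Casimir values:
\begin{equation}\label{cas}
D^*D=4q\Big(\sum_iw_i+\sum_i(\Lambda_i-w_i)(\Lambda_i+w_i+9-2i)\Big).
\end{equation}
Here $\sum w_i=2l$, and the terms of the second sum are nonnegative.

If $\Lambda$ contains no type \eqref{plus}, we take $j=1$. Otherwise $\Lambda_2=\Lambda_3=j/2$, which determines $j$. A vertical type $l\omega$ in $\Lambda$ must then have $l=j$. A vertical type $(l-1)\omega+(1,1,0,0)$ must have $l=j-1$ and $\Lambda_3-w_3=1$. In the two cases \eqref{cas} is at least $8qj$ and $12qj$ respectively.
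\end{proof}

\section{Proofs of the results}

\begin{proof}[Proof of Theorem \ref{t1}]
Consider two invariant continuous varifolds on $(\s^{15},g)$, each with probability measures on the fibres $G_x$. The first, $\mu_H$, is concentrated on the planes $\cH_x$. The second, $\mu_V$, is uniformly distributed on the planes $\cV_x\oplus\R e$, where $e$ is a unit horizontal vector. Throughout this proof the two orientations of a plane receive equal weight.

The varifold $\mu_H$ is stationary, because $\dv_\cH V=\dv V-\dv_\cV V$ and the fibres are minimal. The varifold $\mu_V$ is an average of the closed minimal submanifolds $\pi^{-1}(\gamma)$, where $\gamma$ runs over the great circles. So it is stationary too.

\medskip
\noindent\textbf{First step: a model inequality.}
Let $\widetilde Q_H$ be the form $Q_{\mu_H}$ with $R$ replaced by $\widetilde R$. We claim that, for some $c_3>0$,
\begin{equation}\label{model}
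\widetilde Q:=\widetilde Q_H+\tfrac1{12}Q_{\mu_V}\ge c_3\|\cdot\|_0^2 .
\end{equation}

Write $V=Y+U$. On $P=\cH$ we have
\begin{align*}
\sum_i|(\nabla_{e_i}V)^\perp|^2&=|DU|^2+7|Y|^2-2\la\mathcal SU,Y\ra,\\
N_P(V)&=(\tr DY)^2-\tr(DY)^2-2\tr(J_UDY)+8|U|^2,\\
\sum_i\widetilde R(V,e_i,e_i,V)&=7(4q-3)|Y|^2+2.08\,|U|^2 .
\end{align*}
Integration by parts gives $\int\tr(J_UDY)=\int\la\mathcal SU,Y\ra$. Moreover, if $R^B$ is the curvature of the base, then $D^2_{e_i,e_j}Y-D^2_{e_j,e_i}Y=R^B(e_i,e_j)Y+2L_{A_{ij}}Y$. Hence
\[
\int\big((\tr DY)^2-\tr(DY)^2\big)=\int\big(28q|Y|^2-2\la\cD Y,Y\ra\big).
\]
With $\mathcal N=\|DU\|_0^2+5.92\,\|U\|_0^2$ we obtain
\begin{equation}\label{QH}
\widetilde Q_H(V)=\mathcal N+\int\big(28|Y|^2-2\la\cD Y,Y\ra-4\la\mathcal SU,Y\ra\big).
\end{equation}

Along $\pi^{-1}(\gamma)$, let $e$ be the horizontal lift of $\gamma'$. The normal part of $V$ is $\eta=Y-\la Y,e\ra e$. We have $|A_\eta|^2=2|\eta|^2$, the curvature term is $(4q+4)|\eta|^2$, and
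\[
\nabla^\perp_{\xi_\alpha}\eta=L_{\xi_\alpha}\eta+J_{\xi_\alpha}\eta-\la J_{\xi_\alpha}\eta,e\ra e .
\]
Discarding $|\nabla_e^\perp\eta|^2$, we get
\[
\mathcal J(\eta)\ge|L\eta|^2+2\sum_\alpha\la L_{\xi_\alpha}\eta,J_{\xi_\alpha}\eta\ra-4q|\eta|^2 .
\]
Let $p_e$ be the projection of $\cH$ onto $e^\perp$, so that $\eta=p_eY$ and $L\eta=p_eLY$. The averages of $p_e$ and $p_eJ_Up_e$ over $e$ are $\frac78\mathrm{Id}$ and $\frac34J_U$. By \eqref{jac},
\begin{equation}\label{QV}
Q_{\mu_V}(V)\ge\int\big(\tfrac78|LY|^2-\tfrac32\la\cD Y,Y\ra-\tfrac72q|Y|^2\big).
\end{equation}
From \eqref{QH}, \eqref{QV} and Lemma \ref{l3}(2),
\[
\widetilde Q(V)\ge\mathcal N-4\int\la\mathcal SU,Y\ra+\int\la f(\cD)Y,Y\ra,
\]
where, with exact coefficients,
\[
f(\lambda)=\tfrac7{96}\lambda^2-2.505625\,\lambda+27.74625 .
\]

As $\widetilde Q$ is invariant, it suffices to prove \eqref{model} on each isotypic component with a uniform constant. Take $j$ as in Lemma \ref{l3}(3), and put $\lambda=q(j+6)\ge6.09$. Parts (1) and (3) of that lemma give
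\[
\|\mathcal SU\|_0^2\le r(\lambda)\mathcal N,\qquad
r(\lambda)=\frac{8qj+48q}{8qj+5.92}=\frac{\lambda}{\lambda-4.48}\in(1,4).
\]
The inequality $f(\lambda)>4r(\lambda)$ is equivalent to
\[
(\lambda-4.48)(f(\lambda)-4)>17.92 .
\]
The minimum of $f-4$ on $\R$ is greater than $2.22$, so the left side exceeds $18$ for $\lambda\ge12.8$. On $[6.09,12.8]$ the left side is concave, and at $6.09$ it exceeds $1.61\cdot11.19>18$. Thus $f>4r$ on $[6.09,\infty)$.

In addition, $f/r\to\infty$ as $\lambda\to\infty$, and $f>27$ on $(-\infty,0]$. So there is $\gamma_0>1$, independent of the component, such that $f(\cD)\ge4\gamma_0r(\lambda)$ on it. Therefore
\[
\widetilde Q(V)\ge\mathcal N-4\sqrt{r\mathcal N}\,\|Y\|_0+4\gamma_0r\|Y\|_0^2\ge c\,\big(\mathcal N+r\|Y\|_0^2\big),
\]
with $c>0$ depending only on $\gamma_0$. This proves \eqref{model}. We fix $\tau>0$ with $\tau c_2\le c_3$.

\medskip
\noindent\textbf{Second step: the metric.}
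Let $\Gamma\subset\Spin(9)$ be the finite group of elements lying over the diagonal matrices of $SO(9)$. There is no nonzero $\Gamma$-invariant Killing field. Indeed, the Ricci eigenvalues on $\cH$ and $\cV$ are $10.36$ and $12.5414$, so any Killing field preserves both distributions and projects to a Killing field of $\s^8$. If it is $\Gamma$-invariant, the projection is zero. Then it is a vertical field with $DU=0$, and it vanishes by Lemma \ref{l3}(3). Consequently $\mathcal K$ is defined on all $\Gamma$-invariant fields.

Let $\eps>0$ be small. The group $\Gamma$ acts freely outside a closed null set. So we can choose, equivariantly, finitely many disjoint coordinate balls $\Omega_a$ and functions $\chi_a,\zeta_a\in C_c^\infty(\Omega_a,[0,1])$ as follows. In the coordinates $(x,z)\in\R^8\times\R^7$ of $\Omega_a$, the metric $g$ is $\eps$-close in $C^0$ to the Euclidean one, and $\cH$ is $\eps$-close to $P_a=\mathrm{span}\{\partial_{x_i}\}$. Also, $\zeta_a=1$ on the support of $\chi_a$, and $\chi=\sum\chi_a$ equals $1$ outside a set of volume less than $\eps$.

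Let $\psi:\R^7\to[0,1]$ be a logarithmic cutoff. That is, $\psi=1$ near $0$, $\psi$ is supported in $\{|z|<\eps\}$, and $|z||\partial\psi|+|z|^2|\partial^2\psi|\le\eps$. Put
\[
h=\psi(z)\Big(0.74\,|z|^2|dx|^2-\frac{1-q^2}{3}\big(|z|^2|dz|^2-\la z,dz\ra^2\big)\Big).
\]
Let $\varphi\ge0$ be a smooth function with integral $1$, supported in $\{\psi=1\}$. Extend $\psi$, $\varphi$ and the coefficients of $h$ to be $\mathbb Z^7$-periodic. For $t>0$, let $\psi_t$, $\varphi_t$, $h_t$ be obtained by evaluating them at $z/t$, and define
\[
g_t=g+t^2\sum_a\zeta_ah_t .
\]
Then $g_t\to g$ in $C^1$ as $t\to0$.

In the rest of the proof, $o(1)$ refers to $t\to0$ with $\eps$ fixed, and the constants in $O(\eps)$ do not depend on the choices above. The flat linearized curvature of the bracket in $h$ changes $m$ by $-0.74$ and $v$ by $1-q^2$ in \eqref{curv}, and changes nothing else. Hence the curvature of $g_t$ is
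\begin{equation}\label{Rt}
R_t=R+\sum_a\zeta_a\psi_t\,(\widetilde R-R)+O(\eps)+o(1).
\end{equation}
Since $0.26/1.02>0.254$, Lemma \ref{l2} shows that a constant multiple of $g_t$ has $0.254<K<1$ when $\eps$ and then $t$ are small.

\medskip
\noindent\textbf{Third step: the varifold.}
Let $\mu_a$ be defined on $\Omega_a$ like $\mu_H$, with $P_a$ in place of $\cH$, and put
\[
\alpha_t=(1-\chi)\mu_H+\sum_a\chi_a\varphi_t\,\mu_a+\tfrac1{12}\mu_V .
\]
Let $\Pi_0$ be the tensor of $\mu_H+\frac1{12}\mu_V+\tau\iota$, which is divergence free. Set
\[
\Pi_t=\Pi_0+\sum_a\chi_a(\varphi_t-1)\Pi_{P_a}.
\]
The tensor of $\alpha_t+\tau\iota$ in the metric $g_t$ is $\Pi_t+O(\eps)+o(1)$.

Because $d\varphi_t$ vanishes on $P_a$, we have
\[
\dv\Pi_t=\sum_a(\varphi_t-1)\dv(\chi_a\Pi_{P_a}).
\]
This field is bounded and converges weakly to zero. Also $\mathcal C_t=\nabla^{g_t}-\nabla$ tends to zero uniformly. So, for small $t$, a Neumann series solves
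\[
u_t+\mathcal C_t(\mathcal Ku_t)=-\dv\Pi_t-\mathcal C_t(\Pi_t)
\]
among $\Gamma$-invariant $L^{16}$ fields, and $u_t\rightharpoonup0$. By compactness, $\mathcal Ku_t\to0$ uniformly.

The tensor $\Pi_t+\mathcal Ku_t$ satisfies \eqref{stat} for $g_t$. By Lemma \ref{l1}(2), it is the $g_t$-tensor of
\[
\mu_t=\alpha_t+(\tau+\rho_t)\iota,\qquad\text{with}\quad\sup|\rho_t|=O(\eps)+o(1).
\]
Thus $\mu_t$ is a continuous positive varifold which is stationary for $g_t$.

\medskip
\noindent\textbf{Fourth step: coercivity.}
Write $Q^t$ for second variation forms computed in $g_t$. Take a sequence $t\to0$ and fields $V_t$ with $\|V_t\|_1=1$. After passing to a subsequence, $V_t\to V$ weakly in $H^1$ and strongly in $L^2$. For fixed $\eps$ the densities of $\mu_t$ are bounded. So, up to $o(1)$, we may compute $Q^t$ with the metric and connection of $g$ and the curvature \eqref{Rt}.

Consider first the terms weighted by $\chi_a\varphi_t$. They involve only $x$-derivatives of $V_t$. As in the div--curl lemma \cite{Mu},
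\begin{equation}\label{dc}
\varphi_t\,\partial_{x_i}V_t=\partial_{x_i}(\varphi_tV_t)\rightharpoonup\partial_{x_i}V\qquad\text{weakly in }L^2 .
\end{equation}
Apply $|b_t|^2\ge2\la b_t,b\ra-|b|^2$ to $b_t=(\nabla_{e_i}V_t)^\perp$ and $b=(\nabla_{e_i}V)^\perp$. By \eqref{dc},
\[
\liminf\int\chi_a\varphi_t|b_t|^2\ge\int\chi_a|b|^2 .
\]
The leading part of $\int\chi_a\varphi_tN_{P_a}(V_t)$ has the form
\[
\int\varphi_t\,c^{ij}_{lm}\,\partial_{x_i}V_t^l\,\partial_{x_j}V_t^m\,dx\,dz
=-\int(\partial_{x_i}c^{ij}_{lm})\,V_t^l\,\varphi_t\,\partial_{x_j}V_t^m\,dx\,dz,
\]
where $c^{ij}_{lm}$ is smooth, compactly supported and skew in $i,j$. By \eqref{dc}, this part and the lower order ones converge, and the total limit is $\int\chi_aN_{P_a}(V)$. Finally, $R_t=\widetilde R+O(\eps)+o(1)$ on the support of $\chi_a\varphi_t$, and $\varphi_tV_t\otimes V_t\rightharpoonup V\otimes V$.

In the remaining terms of $\alpha_t+\tau\iota$, the densities are bounded independently of $\eps$. The mean of $\psi$ is $O(\eps)$, so in the limit we may replace $R_t$ by $R$ there with an error $O(\eps)$. These terms are then weakly lower semicontinuous. By the Sobolev inequality, $\int_{\{\chi\ne1\}}|V|^2\le C\eps^{2/15}$. Since $P_a$ is $\eps$-close to $\cH$, we conclude that
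\[
\liminf Q^t_{\alpha_t}(V_t)\ge\widetilde Q(V)-C\eps^{2/15}.
\]
Now \eqref{model} and Lemma \ref{l1}(1) give
\[
\liminf Q^t_{\mu_t}(V_t)\ge\tau c_1+(c_3-\tau c_2)\|V\|_0^2-C\eps^{2/15}\ge\tfrac12\tau c_1
\]
if $\eps$ is small. Hence $\mu_t$ is coercive for all small $t$.

\medskip
\noindent\textbf{Fifth step: openness.}
Fix such a pair $(g_t,\mu_t)$, rescale it so that $0.254<K<1$, and use it as the background. This metric has no nonzero Killing field, since $\mu_t$ is coercive and isometries preserve mass.

Let $\Pi$ be the tensor of $\mu_t$. For a $C^2$-close metric $g'$, the equation $u+\mathcal C(\mathcal Ku)=-\mathcal C(\Pi)$ has a small solution. By \eqref{stat} and Lemma \ref{l1}(2), some $\mu_t+\rho\iota$ with $\rho$ uniformly small is stationary for $g'$. It is still positive. It is also coercive, because the coefficients of its second variation are uniformly close to those of $\mu_t$.
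\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Put $p=n-k$. Giving equal weight to both orientations, we may assume that the given varifold $\mu_0$ has $\partial\mu_0=0$. Fix $c_0>0$ such that $Q_{\mu_0}-c_0\|\cdot\|_0^2$ is still coercive.

\medskip
\noindent\textbf{First step: blocks.}
Let $b$ be an orthonormal frame of $M$. In the normal coordinates $(x,z)\in\R^k\times\R^p$ defined by $b$, the Cauchy--Kovalevskaya theorem gives a minimal graph $z=u(x)$ with $u=\partial_{x_k}u=0$ on $\{x_k=0\}$. It depends analytically on $b$. For small $s>0$, let $D=D_b$ be the part of the graph over $\{|x|\le s\}$, with its natural orientation, and let $S=\partial D$.

Trivialize the normal bundle of $S$ in $M$ by an orthonormal frame which is analytic in the point and in $b$, and whose first vector is the outer conormal of $D$. Each $\omega\in\s^p$ then defines a unit normal field along $S$. Again by Cauchy--Kovalevskaya, there is a minimal collar $C_\omega$ issuing from $S$ with inner conormal $\omega$. It has a parametrization
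\[
(y,t)\longmapsto\exp_y\big(t\omega+O(t^2)\big),\qquad y\in S,\quad0\le t<t_0,
\]
which is analytic in all parameters. By compactness, $t_0$ can be chosen to depend only on $s$. If $t_0$ is small, $(y,\omega,t)$ are polar coordinates on a punctured neighbourhood of $S$.

Let $\beta(y,\omega,t)\ge0$ be a smooth cutoff which equals $1$ near $t=0$ and $0$ near $t=t_0$. Let $d\omega$ be the uniform probability measure, and put $m(\omega)=p+3+(p+1)\omega_1$. Give $C_\omega$ the weight $\beta(m+1)/2$ with the orientation which continues that of $D$, and the weight $\beta(m-1)/2$ with the opposite one. The integral of these weighted collars with respect to $d\omega$ is the \emph{fan}. The sum $B$ of the disk and the fan is a \emph{block}. The fan is continuous away from $S$, and its mass measure is absolutely continuous.

The two weights differ by $\beta$, and $\int m(\omega)\,\omega\,d\omega$ is the outer conormal of $D$. So the contributions of $S$ to $\partial B$ and to $\delta B$ cancel. Both $\partial B$ and $\delta B$ are therefore represented by continuous fields, supported on the support of $d\beta$.

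\medskip
\noindent\textbf{Second step: the second variation of a block.}
Let $V^S$ and $\phi$ be the components of $V|_S$ tangent and normal to $S$. On the disk or on a collar, with outer conormal $\mathbf n$ along $S$, the field $Z$ of \eqref{jac} satisfies
\[
\la Z,\mathbf n\ra=\la V,\mathbf n\ra\dv_SV-\la\nabla_{V^S}V,\mathbf n\ra+\la\nabla_{V^S}\mathbf n,\phi\ra+\la\phi,\mathbf n\ra\la\sigma(\mathbf n,\mathbf n),\phi\ra .
\]
The first three terms are linear in $\mathbf n$, so they cancel in the sum over the block. Hence
\begin{equation}\label{QB}
Q_B(V)=\int_D\mathcal J(\eta)+j_B(\phi)+\int_{\rm fan}\mathcal J(\eta)+K_B(V).
\end{equation}
Here $j_B$ is a bounded quadratic form on $L^2(S)$ which does not depend on $\beta$, and
\[
K_B(V)=-\int m(\omega)\int_{C_\omega}\la\nabla\beta,Z\ra\,d\omega .
\]
The form $K_B$ is an integral over $M$ of terms $V\cdot\nabla V$ and $V\cdot V$ with continuous coefficients. So it is weakly continuous on $H^1$.

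For small $s$, the Poincar\'e inequality gives, for normal fields $\zeta$ on $D$,
\begin{equation}\label{poin}
\int_D\mathcal J(\zeta)+\frac1{2s^2}\int_S|\zeta|^2\ge\frac12\int_D|\nabla^\perp\zeta|^2+\frac c{s^2}\int_D|\zeta|^2 .
\end{equation}
Define the nonnegative quadratic form
\[
G_D(V)=\sup_\zeta\Big\{\int_D\big(2\mathcal J(\eta,\zeta)-\mathcal J(\zeta)\big)-s^{-2}\int_S|\zeta|^2\Big\}.
\]
From \eqref{poin}, with an integration by parts for the second estimate,
\begin{equation}\label{G}
G_D(V)\le C\int_D\big(|\nabla V|^2+|V|^2\big),\qquad G_D(V)\le Cs\,|D|\,\|V\|_{C^2}^2,
\end{equation}
where $C$ depends only on $M$. Moreover
\[
\int_D\mathcal J(\eta)-G_D(V)=\inf_{\eta'}\Big\{\int_D\mathcal J(\eta')+s^{-2}\int_S|\eta'-\eta|^2\Big\}.
\]
By \eqref{poin}, this is a quadratic form in $\eta|_S$ of absolute value at most $s^{-2}\int_S|\eta|^2$. Adding it to $j_B$, we obtain a bounded form $a_B(\phi)$ on $L^2(S)$, independent of $\beta$.

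For the rest of this step the constants may depend on $s$. Put $E_B(V)=\int_{\rm fan}|\nabla^\perp\eta|^2$, and suppose that $\beta=1$ for $t\le\kappa/2$. At $t=0$, the normal part of $V$ on $C_\omega$ is $\phi-\la\phi,\omega\ra\omega$. Its mean over $\omega$ is $\frac p{p+1}\phi$. Transport $\eta(y,\omega,t)$ back to $t=0$ by the normal connection, average over $\omega$ and over $t\in(\kappa/4,\kappa/2)$, and multiply by $\frac{p+1}p$. Call the result $\hat\phi$. Then $V\mapsto\hat\phi$ is bounded from $L^2(M)$ to $L^2(S)$, and
\begin{equation}\label{trace}
\|\phi-\hat\phi\|_{L^2(S)}^2\le C\kappa E_B(V).
\end{equation}
Likewise, the integral of $|\eta|^2$ over the part $t\le\kappa/2$ of the fan is at most $C\kappa(\|\phi\|^2_{L^2(S)}+\kappa E_B)$. The rest of the fan has bounded density. Taking $\kappa$ small in these estimates, \eqref{QB} yields $Q_B\ge K_B-C_B\|\cdot\|_0^2$. So \emph{the second variation form of every block is tame}.

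Now take $\beta=\beta_0(t/\kappa)$, where $\beta_0$ is nonincreasing, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Call this block $B_b$. As $\beta$ is monotone, the last bound for $\int|\eta|^2$ holds on the whole fan. So \eqref{QB} and \eqref{trace} give
\[
\big|Q_{B_b}-G_D-E_B-a_B(\hat\phi)-K_B\big|\le C\sqrt\kappa\,\big(E_B+\|\hat\phi\|_{L^2(S)}^2\big).
\]
With this constant $C$, put $F_b=a_B(\hat\phi)+K_B-C\sqrt\kappa\,\|\hat\phi\|^2_{L^2(S)}$. For small $\kappa$,
\begin{equation}\label{F}
Q_{B_b}\ \ge\ F_b\ \ge\ Q_{B_b}-G_D-2E_B-2C\sqrt\kappa\,\|\hat\phi\|_{L^2(S)}^2 .
\end{equation}
By Rellich's theorem, $F_b(V)$ is jointly continuous in $b$ and in $V$, when $V$ ranges over the unit ball of $H^1$ with its weak topology.

\medskip
\noindent\textbf{Third step: exchanging diffuse mass for blocks.}
Say that a varifold has \emph{floor} $\tau>0$ if it is the sum of $\tau\iota$, a continuous varifold, and finitely many positive multiples of blocks. Call such a varifold $\mu$ \emph{admissible} if $\delta\mu=0$, $\partial\mu=0$, its disks meet pairwise in sets of $k$-dimensional measure zero, and
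\[
Q':=Q_\mu-c_0\|\cdot\|_0^2\ge c\|\cdot\|_1^2\qquad\text{for some }c>0 .
\]

\smallskip
\noindent\emph{Claim.} There is $c_*>0$, depending only on $M$, with the following property. Let $\mu$ be admissible. Let $\nu$ be a continuous varifold such that $\mu-\nu$ has floor $\tau$ and $\|\nu\|\le c_*\tau$. Then there is an admissible varifold
\[
\mu'=\mu-\nu+\sum_i\theta_iB_{b_i}+\rho\iota
\]
for which $\sup|\rho|$, $|\mass(\mu')-\mass(\mu)|$ and the total mass of the new fans are as small as we wish.
\smallskip

To prove it, approximate $\nu$ in the norm $\|\cdot\|$ by a varifold with smooth density on $G$. Lift the latter to a measure $\bar\nu$ with smooth density on the frame bundle, and put
\[
\nu_{s,\kappa}=\int B_b\,\frac{d\bar\nu(b)}{|D_b|},\qquad G_s=\int G_{D_b}\,\frac{d\bar\nu(b)}{|D_b|}.
\]
Fix a parameter value on the disk or on the fan. When $s$ and then $\kappa$ are small, the map sending $b$ to the corresponding point of $B_b$ is a submersion, $C^1$-close to the bundle projection. Integration over its fibres gives the following facts.
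\begin{enumerate}
\item[(a)] $\nu_{s,\kappa}$ is continuous, and $\|\nu_{s,\kappa}-\nu\|$ is as small as we wish if $\bar\nu$, $s$, $\kappa$ are chosen in this order. The part of $\nu_{s,\kappa}$ coming from the fans has norm at most $C_s\kappa$.
\item[(b)] The integrals of $E_B(V)$ and $\|\hat\phi\|^2_{L^2(S)}$ with respect to $d\bar\nu/|D_b|$ are at most $C_s\kappa\|V\|_1^2$ and $C_s\|V\|_0^2$ respectively.
\item[(c)] By \eqref{G}, $G_s\le C_*\|\nu\|\,\|\cdot\|_1^2$ for small $s$, with $C_*$ depending only on $M$. Also $G_s(V)\to0$ as $s\to0$, first for smooth $V$ and then for every $V\in H^1$.
\end{enumerate}

Set $c_*=c_1/(2C_*)$ and $c'=\frac12\min\{c,\tau c_1/2\}$. We show that
\begin{equation}\label{QG}
Q'-G_s\ge c'\|\cdot\|_1^2\qquad\text{for all small }s .
\end{equation}
If not, there are $s_j\to0$ and smooth fields $V_j\rightharpoonup V$ with $\|V_j\|_1=1$ which violate it. By Lemma \ref{l1}(1) and tameness,
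\[
Q'=\tau c_1\|\cdot\|_1^2+Q_++Q_w,
\]
where $Q_+\ge0$ and $Q_w$ is weakly continuous. We may assume that $Q_+(V_j)$ has a finite limit $\ell$. By Mazur's lemma, convex combinations of the tails of $(V_j)$ converge strongly to $V$. Applying $Q'\ge c\|\cdot\|_1^2$ to them and using the convexity of $Q_+$, we get
\[
c\|V\|_1^2\le\tau c_1\|V\|_1^2+\ell+Q_w(V).
\]
Hence $\lim Q'(V_j)\ge c\|V\|_1^2+\tau c_1(1-\|V\|_1^2)$. On the other hand, $\|V_j-V\|_1^2\to1-\|V\|_1^2$, so (c) gives
\[
\limsup G_{s_j}(V_j)\le\tfrac12\tau c_1(1-\|V\|_1^2).
\]
Thus $\liminf(Q'-G_{s_j})(V_j)\ge2c'$, a contradiction. This proves \eqref{QG}.

The constant $c'$ does not depend on $\bar\nu$, $s$ or $\kappa$. So, by \eqref{F}, \eqref{QG}, (a) and (b), these can be chosen so that
\[
Q'-Q_\nu+\int F_b\,\frac{d\bar\nu(b)}{|D_b|}\ge\frac{c'}2\|\cdot\|_1^2 .
\]
Now replace $d\bar\nu/|D_b|$ by a fine Riemann sum with nodes $b_i$ and weights $\theta_i>0$. For almost every $b$, the disk $D_b$ meets a given disk in a set of $k$-dimensional measure zero, because $\nu_{s,\kappa}$ has bounded density. So the nodes can be chosen successively to keep this property.

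By joint continuity, $\sum\theta_iF_{b_i}$ approximates the integral uniformly on the unit ball of $H^1$. Since $Q_{B_b}\ge F_b$, the varifold $\mu''=\mu-\nu+\sum\theta_iB_{b_i}$ satisfies
\[
Q_{\mu''}-c_0\|\cdot\|_0^2\ge\frac{c'}4\|\cdot\|_1^2 .
\]
Finally, write
\[
\mu''-\mu=(\nu_{s,\kappa}-\nu)+\Big(\sum_i\theta_iB_{b_i}-\nu_{s,\kappa}\Big).
\]
The first term is continuous with small norm. The second has uniformly small first variation and boundary, and small total integral, because $\delta B_b$, $\partial B_b$ and $\mass(B_b)$ depend continuously on $b$. Lemma \ref{l1}(3), applied to each term, gives a small $\rho$ for which $\mu'=\mu''+\rho\iota$ is admissible. This proves the Claim.

\medskip
\noindent\textbf{Fourth step: iteration.}
Let $\mu$ be admissible with floor $\tau$, and let $\mu^d$ be what remains of $\mu$ when its disks are removed. The mass measure of $\mu^d$ is absolutely continuous. So there is a smooth $\chi:M\to[0,1]$, vanishing near the disks, with $\mass(\chi\mu^d)\ge\frac34\mass(\mu^d)$.

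The varifold $\nu=\frac12\chi\mu^d$ is continuous. For $0\le r\le1$, the varifold $\mu-r\nu$ has floor $\tau/2$, since in each block only the cutoff $\beta$ changes. Choose $N$ with $\|\nu\|/N\le c_*\tau/4$. Apply the Claim $N$ times to $\nu/N$, with floor $\tau/4$, keeping the sum of the absolute values of the corrections $\rho$ below $\tau/4$. We obtain an admissible varifold which contains the disks of $\mu$ with the same weights. Its mass is arbitrarily close to $\mass(\mu)$. Its diffuse part has mass at most $\frac58\mass(\mu^d)$ plus an arbitrarily small error, hence at most $\frac34\mass(\mu^d)$.

Starting from $\mu_0$, this produces admissible varifolds $\mu_j$ with $\mass(\mu_j^d)\to0$ and $|\mass(\mu_j)-\mass(\mu_0)|\le\frac12\mass(\mu_0)$. They converge in total variation to a nonzero varifold $\mu_\infty$ of finite mass, which is a countable sum of weighted oriented minimal disks. The relations
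\[
\delta\mu_j=0,\qquad\partial\mu_j=0,\qquad Q_{\mu_j}\ge c_0\|\cdot\|_0^2
\]
pass to the limit on smooth fields and forms. The disks overlap only in null sets, so no cancellation occurs in the current $T$ of $\mu_\infty$. Hence $T$ and $\mu_\infty$ have the same mass, and so do their images under any diffeomorphism. Therefore $T$ has all the stated properties.
\end{proof}

\end{document}
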